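\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\e}{\mathbf e}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\begin{abstract}
We identify the Poisson boundary of a symmetric, finitely supported, expanding on average random walk on a group of real-analytic area-preserving diffeomorphisms of a closed oriented surface other than the torus. It is the space of stable line fields. No discreteness or separation condition is imposed on the group.

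In fact, the stable lines at finitely many typical points already determine the boundary point. This holds for essentially free $C^3$ actions as well, and also on the torus when there is no invariant connection.
\end{abstract}

\title{The Poisson boundary of groups of area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider a countable group $G$, a probability measure $\mu$ on it, and the random walk
$$w_n=g_1g_2\cdots g_n$$
whose increments are independent with law $\mu$. The behavior of $(w_n)$ at infinity is recorded by a measure space, the \emph{Poisson boundary}, which also parametrizes the bounded $\mu$-harmonic functions on $G$ \cite{Fu,KV}. The identification problem asks for a concrete model of this space, built from the geometry of an action of $G$.

The problem was solved for discrete linear groups by Ledrappier \cite{Le}, for hyperbolic groups by Kaimanovich \cite{Ka}, and for mapping class groups by Kaimanovich and Masur \cite{KM}. All these proofs use the discreteness of the action. For a dense linear group the flag variety is in general too small: for rational matrices, one has to add the $p$-adic flag varieties \cite{BS}.

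For groups of diffeomorphisms, the main result is due to Deroin \cite{De}. He showed that a finite quotient of the circle is the Poisson boundary of a non-elementary, strongly locally discrete group of circle diffeomorphisms. Here too the conclusion can fail without discreteness \cite{GKS}. In dimension two, the known identifications go through a second action with some form of discreteness, such as the action of birational maps on the Picard--Manin space \cite{MT}; see \cite{CD} for the link between the action on cohomology and stable manifolds. A group of area-preserving diffeomorphisms of the sphere does not come with such an action. It need not be discrete, and one usually knows nothing about its relations.

In this paper we solve the identification problem for area-preserving groups under the standard hyperbolicity assumption of random surface dynamics \cite{Ch,DD}. Let $S$ be a closed connected oriented Riemannian surface, whose area $\vol$ is normalized to be $1$. All diffeomorphisms preserve the orientation. A finitely supported measure $\mu$ on the diffeomorphisms of $S$ is \emph{expanding on average} if there is $n_0$ such that
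$$\sum_g\mu^{*n_0}(g)\log|Dg(u)|>0\qquad\text{for every unit tangent vector }u.$$
This condition is open, both in the weights and in the $C^1$ topology. Suppose also that $\mu$ is symmetric and the maps preserve area. Then at each $x\in S$ there is almost surely a unique line $\xi(x)\subset T_xS$ which is contracted by $D_xw_n^{-1}$. We call $\xi$ the \emph{stable line field}. It is a random element of the $G$-space $\mathcal L(S)$ of measurable line fields on $S$, taken modulo null sets.

\begin{thm}\label{T:main}
Let $G$ be a group of real-analytic area-preserving diffeomorphisms of a closed connected oriented surface $S$ which is not a torus. Let $\mu$ be a symmetric, finitely supported, generating probability measure on $G$ which is expanding on average. Then $\mathcal L(S)$, equipped with the law of the stable line field, is the Poisson boundary of $(G,\mu)$.
\end{thm}

As far as we know, this is the first identification for groups of surface diffeomorphisms that assumes nothing about the discreteness or the algebraic structure of the group. Distinct elements of word length $n$ may be as close to each other as one likes.

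Theorem \ref{T:main} follows from a more precise statement. The action is \emph{essentially free} if the fixed set of each non-trivial element has area zero, which always holds for analytic maps. By a \emph{connection} we mean a continuous linear connection on $TS$ for which the area form is parallel.

\begin{thm}\label{T:points}
Let $G$ be a group of area-preserving $C^3$ diffeomorphisms of $S$ acting essentially freely, and let $\mu$ be a symmetric, finitely supported, generating probability measure on $G$ which is expanding on average. If $S$ is a torus, assume that $G$ preserves no connection. Then there is $k$ such that, for almost every $(x^1,\dots,x^k)\in S^k$, the $k$ lines
$$\xi(x^1),\dots,\xi(x^k)$$
generate the $\sigma$-algebra of the Poisson boundary of $(G,\mu)$.
\end{thm}

Some hypothesis is needed on the torus. Indeed, let $G=\SL_2(\Z)\ltimes a\Z^2$ with $a$ irrational. The translations fix the stable line fields, which are constant. But they move the stable affine line of the lifted walk on $\R^2$, so they act non-trivially on the Poisson boundary.

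Here are some cases to which the theorems apply.

\begin{coro}
The stable line field gives the Poisson boundary in the following situations.
\begin{enumerate}
\item The measure $\mu$ is uniform on $h_1^{\pm1},\dots,h_d^{\pm1}$, where the $h_a$ are sufficiently $C^\infty$-small analytic area-preserving perturbations of rotations generating a dense subgroup of $\mathrm{SO}(3)$, and are not simultaneously conjugate to rotations.
\item The group $G$ is a suitable finitely generated overgroup of any given finitely generated group of analytic area-preserving diffeomorphisms of the round sphere or of $\R^2/\Z^2$, and $\mu$ ranges over a non-empty open set of symmetric measures on a finite generating set.
\end{enumerate}
\end{coro}

\begin{proof}
In (1), expansion on average is due to Dolgopyat and Krikorian \cite{DK}; see \cite[Section 1.2]{DD}. For (2) on the sphere, start from an example as in (1), for instance one where $h_1$ is a non-trivial twist. On the torus, start from generators of $\SL_2(\Z)$, which expand on average by Furstenberg's theorem \cite[Section 1.2]{DD}. By openness we may add any finite symmetric set of maps with small weights. On the torus we include among them $(x,y)\mapsto(x+\sin^2\pi y,y)$. At the origin this map has trivial $1$-jet and non-trivial $2$-jet, so it preserves no connection.
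\end{proof}

The difficulty caused by non-discreteness resembles the one in the exact overlaps conjecture for self-similar measures \cite{Ho,BV}. That conjecture was recently proved on the line by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}. As in those works, we add up at a single scale the effects of many nearly coinciding words. Their key step, however, depends on the commutativity of addition (see \cite[Section 1]{KK}). We use instead a renewal estimate for the derivative cocycle, and the fact that different points of $S$ are stretched by different amounts. The one deep external input is the exponential mixing theorem of DeWitt and Dolgopyat \cite{DD}. We do not know whether essential freeness can be dropped for non-analytic actions.

\subsection{Sketch of the argument}
Fix $k$ random points, and read the binary digits of their stable lines, each at the speed at which its tangent plane is being stretched. The total information obtained per unit of time is at most the entropy $H(\mu)$, whatever the value of $k$.

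Suppose that, given the $k$ lines, $w_n$ still has entropy $\delta n$. Then we show the following.
\begin{enumerate}
\item This entropy is carried by pairs of words of length $n$ whose $1$-jets at the $k$ points are very close.
\item Switching one such word for the other changes a digit much later. With definite probability, the change shows up in a prescribed line well before it shows up in the others. This forces the digits of that line to carry information.
\item The places where the switches show up do not cluster. Hence, using many values of $n$, they cover a proportion of the digits which does not depend on $k$ or $\delta$.
\end{enumerate}
Thus each line yields information at a rate bounded below independently of $k$, which is impossible when $k$ is large.

\subsection{Structure of the paper}
Section \ref{S:bound} contains the entropy criterion and the spectral gap. In Section \ref{S:stable} we study how the stable line depends on the base point. Section \ref{S:renewal} proves the renewal estimates. In Section \ref{S:entropy} we carry out the three steps above and prove Theorems \ref{T:main} and \ref{T:points}.

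\section{Boundaries, Entropy and Spectral Gap}\label{S:bound}

From now on the hypotheses of Theorem \ref{T:points} are in force. Logarithms are in base $2$. The letters $c,C$ denote positive constants which depend only on $S$ and $\mu$, and may change from line to line. Constants $c_*,C_*$ may also depend on the number $k$ of points, and in Section \ref{S:entropy} on a parameter $\delta$. The proof depends on keeping these two kinds apart.

\subsection{Boundaries}
Let $\omega=(g_1,g_2,\dots)$ be the sequence of increments, and let $\omega^{(t)}=(g_{t+1},g_{t+2},\dots)$. The Poisson boundary is the quotient of the path space defined by the $\sigma$-algebra $\mathcal I$ of events invariant under the time shift of $(w_n)$. Modulo null sets, $\mathcal I$ is the tail $\sigma$-algebra of $(w_n)$. A map $\omega\mapsto\xi_\omega$ to a $G$-space satisfying $\xi_\omega=w_t\xi_{\omega^{(t)}}$ is $\mathcal I$-measurable, and it gives a model of the Poisson boundary exactly when it generates $\mathcal I$. The stable line field, constructed in Lemma \ref{L:basic}, is such a map.

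\subsection{Entropy}
We write $H$ for Shannon entropy and $I$ for mutual information, and we set $h:=\lim H(w_n)/n$. By \cite[Section 1]{KV},
\begin{equation}\label{E:KV}
I(g_1,\dots,g_n;\mathcal I)=nh.
\end{equation}
Let $\x=(x^1,\dots,x^k)$ have law $\vol^k$ and be independent of $\omega$. Put $\xi(\x):=(\xi(x^i))_{i\le k}$.

\begin{lem}\label{L:criterion}
If $H(w_n\mid\x,\xi(\x))=o(n)$, then for almost every value of $\x$ the variable $\xi(\x)$ generates $\mathcal I$.
\end{lem}

\begin{proof}
Given $g_1,\dots,g_t$, the pair $(\x,\xi_\omega(\x))$ carries the same information as $(\y,\xi_{\omega^{(t)}}(\y))$, where $\y=w_t^{-1}\x$ again has law $\vol^k$. By the chain rule, $I(g_1,\dots,g_n;\x,\xi(\x))=nh'$ for some $h'$. The hypothesis gives $h'\ge h$. Comparing with \eqref{E:KV}, we see that $(g_1,\dots,g_n)$ and $\mathcal I$ are conditionally independent given $(\x,\xi(\x))$. Letting $n\to\infty$, we conclude that $\mathcal I$ is conditionally trivial.
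\end{proof}

\subsection{Spectral gap}

\begin{thm}[{\cite[Theorem 1.1]{DD}}]\label{T:DD}
Let $f_1,f_2,\dots$ be independent uniform samples from a finite tuple of area-preserving $C^2$ diffeomorphisms of $S$ which is expanding on average, and let $0<\beta<1$. There are $\gamma>0$ and a random constant $Y$, with $\P(Y\ge R)=O(1/R)$, such that for all $n$ and all $\phi,\psi\in C^\beta(S)$,
$$\Big|\int\phi\cdot(\psi\circ f_n\cdots f_1)-\int\phi\int\psi\Big|\le Ye^{-\gamma n}\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}.$$
\end{thm}

\begin{lem}\label{L:gap}
The Markov operator $\mathcal M$ of the diagonal action on $S^k$ has norm less than $1$ on the functions of mean zero in $L^2(S^k)$.
\end{lem}

\begin{proof}
Assume first that $\mu$ has rational weights, so that Theorem \ref{T:DD} applies to a tuple with repetitions. If $\Phi$ is a tensor product of H\"older functions, one of which has mean zero, then $\langle\Phi,\mathcal M^n\Phi\rangle=O(e^{-\gamma n/2})$. As $\mathcal M$ is self-adjoint, the spectral measure of $\Phi$ is supported in $[-e^{-\gamma/2},e^{-\gamma/2}]$. Such functions span a dense subspace, and the claim follows. In general, $\mu$ dominates a positive multiple of a nearby symmetric measure with rational weights, which is still expanding on average.
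\end{proof}

\section{Stable Lines}\label{S:stable}

\subsection{Basic estimates}
The maps $f_t:=g_t^{-1}$ are independent with law $\mu$, and $w_n^{-1}=f_n\cdots f_1$. For $y\in S$ and $s\le t$ we write
$$y_t:=f_t\cdots f_1(y),\qquad A_{s,t}:=D_{y_s}(f_t\cdots f_{s+1}),\qquad A_t:=A_{0,t}.$$
For a linear map $A$ between Euclidean planes, let $E^-(A)$ be a most contracted line, and let $E^+(A):=E^-(A^{-1})$. We denote by $\sin(\cdot,\cdot)\in[0,1]$ the sine of the angle between two lines, and we identify a line with a unit vector in it.

Estimates of the following kind are standard; compare \cite{Ch,DD}.

\begin{lem}\label{L:basic}
The following hold uniformly in $y\in S$ and in the unit vector $u\in T_yS$.
\begin{enumerate}
\item[(a)] $\P(\log|A_tu|\le ct-R)\le Ce^{-c(t+R)}$ for all $t,R\ge0$.
\item[(b)] The lines $E^-(A_t)$ converge to a line $\xi=\xi(y)$, and
$$\sin(E^-(A_t),\xi)\le Z_t\|A_t\|^{-2},\qquad |A_t\xi|\le(1+Z_t)\|A_t\|^{-1},$$
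where $\P(Z_t>R)\le CR^{-c}$. In particular $\P(\sin(E^-(A_t),\xi)>e^{-ct})\le Ce^{-ct}$.
\item[(c)] $\P(\sin(\xi,u)\le\epsilon)\le C\epsilon^c$.
\item[(d)] $\P(|A_tu|\le\epsilon\|A_t\|)\le C\epsilon^c$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $\gamma>0$, expansion on average gives $\E|A_{n_0}u|^{-\gamma}\le1-c$. Iterating, we get $\E|A_tu|^{-\gamma}\le Ce^{-ct}$, which implies (a).

Next, $\sin(E^-(A_s),E^-(A_{s+1}))\le C\|A_s\|^{-2}$, and $\|A_s\|\ge\|A_t\|\,|A_{t,s}E^+(A_t)|$ for $s\ge t$. Hence (b) holds with $Z_t=C\sum_{s\ge t}|A_{t,s}E^+(A_t)|^{-2}$, which has a bounded moment of order $\gamma/2$. The same argument applies when $t$ is a stopping time.

Let $t=\lfloor c\log(1/\epsilon)\rfloor$, so that $\epsilon\|A_t\|\le1$. If $\sin(\xi,u)\le\epsilon$, then $|A_tu|\le2+Z_t$. This has probability at most $Ce^{-ct}$, proving (c).

Finally, if $|A_tu|\le\epsilon\|A_t\|$, then both $\sin(u,E^-(A_t))$ and $\|A_t\|^{-2}$ are at most $\epsilon$. Thus $\sin(u,\xi)\le(1+Z_t)\epsilon$, and (d) follows from (c).
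\end{proof}

Almost surely $\xi(y)$ is the only line on which $A_t\to0$. Hence the stable line field is equivariant.

\subsection{Differentiating the stable line}
Let $\X$ be the bundle of \emph{frames}, that is, of linear maps $p:\R^2\to T_yS$ preserving the area form. The group $G$ acts on $\X$ on the left, and $\SL_2(\R)$ acts on the right. Fix a right-invariant Riemannian metric on $\X$. It has bounded geometry, since the right action is cocompact. For a frame $p$ at $y$ set
$$\Xi(p):=p^{-1}\xi(y)\in\R/\pi\Z.$$
For an area-preserving Anosov map of a surface, the stable line field is $C^1$ (see \cite{HK}). In our setting this remains true in probability.

\begin{lem}\label{L:diff}
Let $q$ be an orthonormal frame at $y$. There are random linear forms $L$ and $L_t$ on $T_q\X$, with $L_t$ depending only on $f_1,\dots,f_t$, such that
$$\P(\|L-L_t\|>e^{-ct})\le Ce^{-ct},\qquad \P(\|L\|>R)\le CR^{-c}.$$
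If $|v|\le\rho\le1$ and $q'=\exp_qv$, then outside an event of probability $C\rho^c$:
\begin{enumerate}
\item[(a)] $|\Xi(q')-\Xi(q)-L(v)|\le\rho^{1+c}$;
\item[(b)] for every unit $u\in\R^2$, the lengths of the images of $qu$ and $q'u$ under $f_t\cdots f_1$ differ by at most $\rho^{1/4}\|A_t\|$, as long as $\max_{s\le t}\|A_s\|\le\rho^{-2/3}$.
\end{enumerate}
Moreover, $\Xi(q)$ and $L$ depend continuously on $q$ in probability.
\end{lem}

\begin{proof}
Write $N_t:=\|A_t\|$. Fix a small $c_1>0$ and let $\epsilon:=c_1/1000$. Let $\mathcal E_t$ be the event that $N_t\ge e^{c_1t}$, $Z_t\le e^{\epsilon t}$, and
\begin{equation}\label{E:tempered}
\|A_{s,s'}\|\le e^{\epsilon t}N_{s'}/N_s\qquad\text{for }0\le s\le s'\le t.
\end{equation}
Since $N_{s'}\ge N_s|A_{s,s'}E^+(A_s)|$, Lemma \ref{L:basic} gives $\P(\mathcal E_t^c)\le Ce^{-ct}$. Note that \eqref{E:tempered} implies $N_s\le e^{\epsilon t}N_t$.

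Using local orthonormal frame fields along the orbit, write the image under $f_t\cdots f_1$ of a frame $p$ near $q$ as a matrix $M_t(p)$. Put $\Xi_t:=E^-(M_t)$. Let $L_t:=d_q\Xi_t$ if $N_t>2$, and $L_t:=0$ otherwise.

If $M=O\,\mathrm{diag}(N,N^{-1})O'$ with $O,O'$ rotations and $N$ large, and $B\in\SL_2(\R)$ is bounded, then $E^-(BM)-E^-(M)$ is a smooth function of $(BO,N^{-2})$ which vanishes when $N^{-2}=0$. Its differential is therefore at most $CN^{-2}(\|dB\|+\|dM\|/N)$. We apply this with $M=M_t$ and $BM=M_{t+1}$. On $\mathcal E_t$ we have at $q$
$$\|dB\|\le CN_t,\qquad \|dM_t\|\le CN_t+C\sum_{s<t}\|A_{s+1,t}\|N_s^2\le Cte^{2\epsilon t}N_t^2 .$$
Hence, for large $t$,
\begin{equation}\label{E:cauchy}
\|d\Xi_{t+1}-d\Xi_t\|\le Cte^{2\epsilon t}N_t^{-1}\le Ce^{-c_1t/2}.
\end{equation}
Thus $L_t$ converges to some $L$ at the stated rate. The tail bound follows because $\|L_t\|\le C^t$. Continuity in probability follows from the uniform approximation by $\Xi_t$ and $L_t$.

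For (a) and (b) we may assume that $\rho$ is small. Let $t_0:=\lceil c_2\log(1/\rho)\rceil$, where $c_2$ is so small that $N_{t_0}$, and the second derivatives of $\Xi_{t_0}$ where $\|M_{t_0}\|>2$, are at most $\rho^{-1/2}$. Let $t_1>t_0$ be the first time that $N_t>\rho^{-2/3}$. We work on the event that, for all $t\ge t_0$, $\mathcal E_t$ holds and $Z_t\le e^{\epsilon t}$ also at the base point of $q'$. Then $e^{\epsilon t_1}\le\rho^{-1/1000}$.

Let $A'_{s,s'}$ be the cocycle at the base point of any frame on the segment from $q$ to $q'$. We claim that
\begin{equation}\label{E:perturb}
\|A'_{s,s'}-A_{s,s'}\|\le\rho^{3/10}N_{s'}/N_s\qquad\text{for }s\le s'\le t_1.
\end{equation}
We argue by induction on $s'$. By the inductive hypothesis, at each time $s<s'$ the image of the segment projects to a curve of length at most $C\rho N_s\le C\rho^{1/3}$. So corresponding factors in the two products differ by at most $C\rho^{1/3}$. Expanding the product and using \eqref{E:tempered} on each unperturbed stretch, we bound the left side of \eqref{E:perturb} by
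$$e^{\epsilon t_1}\big((1+C\rho^{1/3}e^{\epsilon t_1})^{t_1}-1\big)N_{s'}/N_s.$$
This proves the claim, and (b) follows.

By \eqref{E:perturb}, the estimate \eqref{E:cauchy} holds along the whole segment for $t_0\le t<t_1$. Therefore
$$\Xi_{t_1}(q')-\Xi_{t_1}(q)=L(v)+O(\rho e^{-c_1t_0/2}+\rho^{3/2}).$$
Finally, $|\Xi-\Xi_{t_1}|\le Ce^{\epsilon t_1}\rho^{4/3}$ at both $q$ and $q'$, by Lemma \ref{L:basic}(b). This gives (a).
\end{proof}

\subsection{Non-degeneracy}
We first explain why only the torus needs an extra hypothesis.

\begin{lem}\label{L:flat}
The group $G$ preserves no connection.
\end{lem}

\begin{proof}
Suppose that it preserves one. We show that $S$ is a torus, contrary to our assumptions. If $\Gamma$ is the local connection form, the curvature $\mathsf R=d\Gamma+\Gamma\wedge\Gamma$ is a $G$-invariant linear functional on $C^1$ sections $\psi$ of $\mathfrak{sl}(TS)$. Let $a(\epsilon)$ be the supremum of $|\mathsf R(\psi)|$ over all $\psi$ supported in a ball of radius $\epsilon$, with $|\psi|\le1$ and $|\nabla\psi|\le1/\epsilon$. Since $\Gamma$ is bounded, $a(\epsilon)=O(\epsilon)$.

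Fix a large $\lambda$, and stop the walk when $\|A_t\|$ first exceeds $\lambda$. By Lemma \ref{L:basic}, for every $y$ there are elements $h_1,h_2,h_3$ of a finite set depending only on $\lambda$, such that $\lambda\le\|D_yh_l\|\le C\lambda$ and the lines $E^-(D_yh_l)$ are $c$-separated. The unit nilpotent endomorphisms $n_l$ which have these lines as kernels form a uniformly non-degenerate basis of $\mathfrak{sl}(T_yS)$. Conjugation by $D_yh_l$ shrinks $n_l$ by a factor at least $\lambda^2$.

Let $\psi$ be as above, supported in the $\epsilon$-ball about $y$, and write $\psi=\sum\psi_ln_l$ in a chart. If $\epsilon$ is small in terms of $\lambda$, the image of $\psi_ln_l$ under $h_l$ has size at most $C\lambda^{-2}$ and gradient at most $C\lambda^{-1}/\epsilon$. Its support is covered by $C\lambda^2$ balls of radius $\epsilon/2\lambda$. A partition of unity gives $a(\epsilon)\le Ca(\epsilon/\lambda)$, with $C$ independent of $\lambda$. Taking $\lambda>C$ and iterating, we find that $\mathsf R=0$.

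A continuous connection whose distributional curvature vanishes has local parallel frames \cite{HW}, so $TS$ is a flat bundle. By Milnor's theorem \cite{Mi}, the only closed oriented surface with flat tangent bundle is the torus.
\end{proof}

Let $\xi_1,\dots,\xi_4$ be independent copies of the stable line field. We consider the logarithm of their cross-ratio at $y$:
$$X(y):=\log\frac{\sin(\xi_1(y),\xi_3(y))\,\sin(\xi_2(y),\xi_4(y))}{\sin(\xi_1(y),\xi_4(y))\,\sin(\xi_2(y),\xi_3(y))}.$$

\begin{lem}\label{L:nondeg}
\begin{enumerate}
\item[(a)] For almost every $y$ we have $\min_{|v|=1}\E\min(1,|L(v)|)>0$.
\item[(b)] For a positive measure set of pairs $(y,y')$, the random variables $X(y)$ and $X(y')$ are linearly independent.
\item[(c)] For all $y\in S$ and $\theta\in\R$ we have $\E(1-\cos\theta X(y))\ge c\theta^2(1+|\theta|)^{-C}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The form $L$ is the derivative of $\Xi$ in probability, and it extends to all frames by right equivariance. Let $V_p:=\{v\in T_p\X:L(v)=0\text{ a.s.}\}$. This field of subspaces is right-invariant and has closed graph. It is $G$-invariant because $\xi$ is equivariant and $\mu$ is symmetric.

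If $v\neq 0$ is vertical, then $L(v)$ is the value at $\Xi(p)$ of a non-zero projective vector field. Since $\Xi(p)$ has no atoms, $v\notin V_p$. Thus $V$ projects injectively onto an invariant field of subspaces of $TS$, whose dimension is almost everywhere constant by Lemma \ref{L:gap}.

Suppose this is a line field $E$. Then $g\mapsto\int\log|Dg(E)|\,d\vol$ is a homomorphism, so it has mean zero under $\mu^{*n_0}$. This contradicts expansion on average. If the dimension is $2$ almost everywhere, then by closedness it is $2$ everywhere and $V$ is continuous. This contradicts Lemma \ref{L:flat}. Hence $V=0$ almost everywhere, and (a) follows by compactness of the unit sphere.

(b) By Lemmas \ref{L:basic}(c) and \ref{L:diff}, $y\mapsto X(y)$ is a continuous map to $L^2\setminus\{0\}$. Suppose (b) fails. Since $S$ is connected, for all $y,y'$ we then have $X(y')=aX(y)$ for some $a>0$. By exchangeability, the same holds after any permutation of the four lines.

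Consider the three products of sines given by the three pairings of four lines. By Ptolemy's identity, the largest is the sum of the other two. This relation must survive raising to the power $a$, so $a=1$. The ratios of the three products determine the cross-ratio. So the cross-ratio of $\Xi_1(p),\dots,\Xi_4(p)$, as a random variable, does not depend on $p$.

Differentiating in probability gives, for each $v$, a linear relation between the four copies $L^1(v),\dots,L^4(v)$. Its coefficients are non-zero and independent of $v$. Fix typical values of the first three copies, and choose a vertical $v'$ with $L^l(v')=L^l(v)$ for $l\le3$. Then $L^4(v-v')=0$ almost surely. For non-vertical $v$ this contradicts (a).

(c) By the pigeonhole principle, $\P(\sin(\xi_3,\xi_4)\le\epsilon)\ge c\epsilon$. By Lemma \ref{L:basic}(c), for small $\epsilon$ there is then probability at least $c\epsilon$ that $\epsilon^C\le\sin(\xi_3,\xi_4)\le\epsilon$, while the five other sines are at least $c$. On this event $c\epsilon^C\le|X|\le C\epsilon$. Take $\epsilon=c/(1+|\theta|)$.
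\end{proof}

\section{Renewal Estimates}\label{S:renewal}

Fix $k\ge2$. Extend $(f_t)$ to an i.i.d.\ sequence indexed by $\Z$, and let $(\x_t)$ be the orbit of an independent point $\x_0=\x$ of law $\vol^k$. This process is stationary. Set
$$\F_{\le t}:=\sigma(\x_t,\ f_s:s\le t),\qquad \F_{\ge t}:=\sigma(\x_t,\ f_s:s>t).$$
By Lemma \ref{L:gap}, if $Y$ is $\F_{\le t}$-measurable and $Y'$ is $\F_{\ge t+m}$-measurable, then
\begin{equation}\label{E:cov}
|\E YY'-\E Y\,\E Y'|\le e^{-c_*m}\|Y\|_2\|Y'\|_2.
\end{equation}

A superscript $i$ refers to the orbit of $x^i$. We omit it when only one orbit is involved. Let $\xi_t^i$ be the stable line at $x^i_t$ of the sequence $f_{t+1},f_{t+2},\dots$, and let $\eta^i_t$ be the stable line at $x_t^i$ of $f_t^{-1},f_{t-1}^{-1},\dots$. Since $\mu$ is symmetric, given $\x_t$ these two sequences are independent and have the same law. We define the additive cocycle
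$$b^i_t:=2\log|A^i_t\eta^i_0|.$$
Its increments are bounded. By Lemma \ref{L:basic}, for $s\le t$ and $R\ge0$,
\begin{align}
\P\big(b_t-b_s\le c(t-s)-R\mid\F_{\le s}\big)&\le Ce^{-c(t-s+R)},\label{E:drift}\\
\P\big(b_t-b_s\le2\log\|A_{s,t}\|-R\mid\F_{\le s}\big)&\le Ce^{-cR}.\label{E:norm}
\end{align}
Applying \eqref{E:drift} at the first visit to an interval, we obtain
\begin{equation}\label{E:occ}
\E\,\#\{t\ge0:b_t\in[z,z+1]\}\le C\qquad\text{for all }z\in\R.
\end{equation}

\subsection{An oscillatory estimate}
Write $\e(z):=\exp(\sqrt{-1}\,z)$. The next lemma is in the spirit of Dolgopyat's work on rapid mixing \cite{Do}. As in \cite{DJ}, the cancellation comes from a cross-ratio.

\begin{lem}\label{L:fourier}
There is $0<\kappa\le1/30$ with the following property. Suppose that $\theta\in\R^k$ satisfies $|\theta|\ge s^{-1/3}$, and that either $\theta$ has one non-zero coordinate and $|\theta|\le s^\kappa$, or it has at most two and $|\theta|\le s^{-1/20}$. If $Y$ is $\F_{\le s/3}$-measurable, $Y'$ is $\F_{\ge2s/3}$-measurable, and $|Y|,|Y'|\le1$, then
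$$\Big|\E\Big[Y\,\e\Big(\sum_i\theta_ib^i_s\Big)Y'\Big]\Big|\le C_*\exp(-s^{1/20}).$$
\end{lem}

\begin{proof}
We may assume that $s$ is large. Let $m:=\lceil s^{1/10}\rceil$. Take times $t_1<\dots<t_J$ in $[s/3,2s/3]$ with spacing $m$, where $J\ge cs^{9/10}$, and put $t_0:=0$, $t_{J+1}:=s$. Let $F_l$ be the word read during $(t_l,t_{l+1}]$, and let $B_l:=A_{t_l,t_{l+1}}$. By Lemma \ref{L:basic}, outside an event of probability $Cse^{-cm}$,
$$b_s=b_{t_1}+\sum_{l=1}^J\Big(2\log\|B_l\|+2\log\sin\big(E^+(B_{l-1}),E^-(B_l)\big)\Big)+O(se^{-cm}).$$
We replace each $b_s^i$ by the main term, at an acceptable cost.

Given $\x_{t_l}=\y$, the words $F_{l-1}$ and $F_l$ are independent. Let $\mathcal T_\y:L^2(F_l)\to L^2(F_{l-1})$ be the operator with kernel
$$\e\Big(2\sum_i\theta_i\log\sin\big(E^+(B^i_{l-1}),E^-(B^i_l)\big)\Big),$$
defined to be $1$ where a sine vanishes. Then $\|\mathcal T_\y\|\le1$, and
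$$\|\mathcal T_\y\|^4\le\mathrm{tr}\,(\mathcal T_\y^*\mathcal T_\y)^2=\E\cos\Big(2\sum_i\theta_iX(y^i)\Big)+O(se^{-cm}).$$
We use Lemma \ref{L:nondeg}(c) in the first case, with $\kappa$ small, and Lemma \ref{L:nondeg}(b) in the second. In both cases $\|\mathcal T_\y\|\le1-cs^{-2/3}$ on a set $E\subset S^k$ of measure at least $c$.

Multiply $Y'$ by the phases coming from the norms of index at least $l$ and from the sines of index greater than $l$. Let $\psi_l(\x_{t_l},F_l)$ be the conditional expectation of this product given $\F_{\le t_{l+1}}$, and put $h_l(\y):=\|\psi_l(\y,\cdot)\|_2$. Then $|\psi_{l-1}|=|\mathcal T_{\x_{t_l}}\psi_l(\x_{t_l},\cdot)|\le h_l(\x_{t_l})$. Hence
$$\|h_{l-1}\|_2^2\le\int\|\mathcal T_\y\|^2h_l(\y)^2\,d\y,\qquad \|h_{l-2}\|_2\le\|\mathcal M^mh_l\|_2 .$$
If $\|h_l\mathbf 1_E\|_2\ge\frac14\vol^k(E)\|h_l\|_2$, we use the first inequality. Otherwise $\int h_l\le(1-c)\|h_l\|_2$, and we use the second together with Lemma \ref{L:gap}. Either way, $\|h_{l-2}\|_2\le(1-c_*s^{-2/3})\|h_l\|_2$. The expectation we want is at most $\|h_1\|_2\le\exp(-c_*s^{1/5})$.
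\end{proof}

\subsection{Coincidences}
Fix a Schwartz function $\Phi\ge\mathbf 1_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. Fix also a smooth cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$\K_s(z):=\frac{s^{1/3}}{s^{2/3}+z^2}=\frac12\int e^{-s^{1/3}|\theta|}\,\e(\theta z)\,d\theta.$$
In the following proposition no regularity is required of $\alpha$ and $\beta$, and the leading constant does not depend on $k$.

\begin{prop}\label{P:renewal}
Let $n\ge1$, $s_0\ge10n$ and $s_0^{-\kappa}\le\epsilon\le3$. Let $\alpha,\beta$ be random positive measures on $\R$ of mass at most $W$, such that $\alpha$ is $\F_{\le n}$-measurable and $\beta$ is $\F_{\ge-n}$-measurable. Let $\beta_s$ be $\beta$ evaluated on the process shifted by $s$ units of time. Then
$$\sum_{s\ge s_0}\E\,(\alpha\otimes\beta_s)\{(u,v):|b_s+v-u|\le\epsilon\}\le C\epsilon\,\E\alpha(\R)\,\E\beta(\R)+C_*W^2\exp(-s_0^\kappa).$$
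\end{prop}

\begin{proof}
Bound the indicator by $\Phi(z/\epsilon)$, where $z=b_s+v-u$, and split its Fourier integral using $\chi(s^{1/3}\theta)$. By Lemma \ref{L:fourier}, the high frequencies contribute at most $C_*W^2\exp(-s^{1/20})$. Integrating by parts twice, we bound the low frequency part by $C\epsilon\K_s(z)$.

Let $m:=\lceil s^{1/10}\rceil$. By \eqref{E:norm}, outside an event of probability $Ce^{-cm}$,
$$b_s=b_n+2\log\|A_{n+m,s-n-m}\|+2\log\|A_{s-n,s}\|+O(m).$$
A shift by $O(m)$ changes $\K_s$ by a bounded factor. We now use the Fourier representation of $\K_s$ and apply \eqref{E:cov} twice. At a cost of $CW^2e^{-c_*m}$, this lets us treat the middle term and the pairs $(\alpha,b_n)$ and $(\beta_s,\|A_{s-n,s}\|)$ as independent.

The laws of the two pairs do not depend on $s$. The middle term has the law of $b_{s-2n}+O(m)$, outside probability $Ce^{-cm}$. So it remains to show that
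$$\sup_z\sum_{s\ge10n}\E\,\K_s(b_{s-2n}-z)\le C.$$
Outside probability $Ce^{-cs}$ we have $cs\le b_{s-2n}\le Cs$. Thus the terms for which $s$ is not comparable to $z$ are $O(s^{-5/3})$. For the others $\K_s\le C\K_z$, and \eqref{E:occ} applies.
\end{proof}

\subsection{A race between the points}
For a large integer $r$, let $m:=\lceil r^{1/40}\rceil$ and $a^i_t:=2\log\|A^i_{m,t}\|$.

\begin{defin}\label{D:race}
Let $\tau$ be the first time $t\ge m$ at which $a^i_t\ge r-r^{1/20}$. We say that $i$ \emph{wins the race to $r$} if $\tau\le r^2$, and $a^{i'}_t\le r-r^{1/10}$ for all $i'\ne i$ and $m\le t\le\tau$.
\end{defin}

\begin{lem}\label{L:race}
The probability that $i$ wins the race to $r$ tends to $1/k$ as $r\to\infty$.
\end{lem}

\begin{proof}
The $k$ events are disjoint and equally likely. Suppose none of them occurs, and consider the first time $t$ at which some $a^i_t$ reaches $r-r^{1/20}$. By \eqref{E:drift} and \eqref{E:norm}, except with probability $o(1)$, we have $cr\le t\le Cr$, and two of the numbers $b^1_t,\dots,b_t^k$ lie within $R:=3r^{1/10}$ of $r$.

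For a given $t$ and a given pair of indices, bound the indicator of this event by $\Phi(z_1/R)\Phi(z_2/R)$, where $z_1,z_2$ are the two differences with $r$. Split the Fourier integral using $\chi(t^{1/3}\theta_1)\chi(t^{1/3}\theta_2)$. The high frequencies are negligible by Lemma \ref{L:fourier}. The low frequency part is at most $CR^2\K_t(z_1)\K_t(z_2)\le CR^2r^{-1/3}\K_r(z_1)$. By \eqref{E:occ}, the sum of the expectations over $t$ is $O(R^2r^{-1/3})=o(1)$.
\end{proof}

\section{The Entropy Argument}\label{S:entropy}

By Lemma \ref{L:criterion}, it is enough to prove the following.

\begin{prop}\label{P:main}
Let $k\ge2$ and $\delta>0$. If $H(w_n\mid\x,\xi(\x))\ge\delta n$ for infinitely many $n$, then $k\le C$.
\end{prop}

Throughout this section $k$ and $\delta$ are fixed, and $n$ denotes a large integer for which this inequality holds. Terms $o(1)$ tend to zero as $n\to\infty$.

\subsection{Reading the digits}
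Let $z^i\in\R$ be the cotangent of the oriented angle from $\eta^i_0$ to $\xi^i_0$. Let $\nu$ be the conditional law of $(z^1,\dots,z^k)$ given $\F_{\le0}$. In the orthonormal frames $(\eta_t,\eta_t^\perp)$ the cocycle is triangular. Hence
\begin{equation}\label{E:affine}
z^i=2^{-b^i_t}\cot\angle(\eta^i_t,\xi^i_t)+\text{an $\F_{\le t}$-measurable number}.
\end{equation}

Let $U,U'$ be uniform on $[0,1]$, independent of each other and of the process. A \emph{configuration} $\omega$ now consists of $\x_0$, $(f_t)_{t\in\Z}$, $U$ and $U'$. The intervals of \emph{generation} $T\ge0$ are the sets $U+2^{-T}[a,a+1)$ with $a\in\Z$. Two points at distance $d$ lie in different such intervals with probability at most $2^Td$. For $\mathbf T=(T^1,\dots,T^k)$, let $\mathcal B(\mathbf T)\subset\R^k$ be the box whose $i$th side is the interval of generation $T^i$ containing $z^i$. Set
$$T^i_t:=\Big\lfloor U'+\max_{0\le s\le t}b^i_s\Big\rfloor.$$
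We join $\mathbf T_t$ to $\mathbf T_{t+1}$ by unit steps, raising the coordinates in the order $1,\dots,k$. This defines a monotone lattice path, which we call the \emph{schedule}.

\begin{defin}
We say that the digit $(i,T)$ is \emph{read} at the step $\mathbf T\to\mathbf T'$ of the schedule which raises the $i$th coordinate from $T$ to $T+1$. Its \emph{information} is
$$\Sigma^i(T):=\log\frac{\nu(\mathcal B(\mathbf T))}{\nu(\mathcal B(\mathbf T'))}\ge0.$$
For an interval $I$, we let $\Sigma^i(I)$ be the sum of $\Sigma^i(T)$ over the integers $T\in I$.
\end{defin}

\begin{lem}\label{L:budget}
For every $N$ we have $\E\sum_i\Sigma^i([0,T^i_N))\le NH(\mu)+Ck$.
\end{lem}

\begin{proof}
The sum telescopes, and is at most $-\log\nu(\mathcal B(\mathbf T_N))$. The measure of this box is at least $\mu(f_1)\cdots\mu(f_N)$ times its conditional measure given $\F_{\le N}$. So the expectation is at most $NH(\mu)+H(\mathcal B(\mathbf T_N)\mid\F_{\le N},U,U')$.

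By \eqref{E:drift} and Lemma \ref{L:basic}(c), both $(T^i_N-b^i_N)^+$ and $\log^+|\cot\angle(\eta^i_N,\xi^i_N)|$ have bounded mean. By \eqref{E:affine}, the $i$th side of the box is therefore specified by an integer with bounded logarithmic moment. Such an integer has bounded entropy.
\end{proof}

\subsection{Pairs of close words}
Let $\mathcal W:=(\mathrm{supp}\,\mu)^n$, with the product measure $P$. A word $F=(f_1,\dots,f_n)$ acts as $f_n\cdots f_1$. Given $\x\in S^k$, choose frames $p^i$ at $x^i$, and define
$$d(F,F'):=\max_i\mathrm{dist}(Fp^i,F'p^i).$$
This does not depend on the frames. By essential freeness, for almost every $\x$ it vanishes only if $F$ and $F'$ give the same element of $G$.

There are at most $|\mathcal W|^2$ distances. So for an integer $g\le Cn$ we can choose $\lambda\in[1,2)$, as a measurable function of the set of distances, such that the radii $\rho_r:=\lambda2^{-r}$ satisfy:
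\begin{equation}\label{E:padding}
\text{no distance lies in an interval }(\rho_r,\rho_r+\rho_{r+g}].
\end{equation}
Let $\pi_r(F):=P\{F':d(F,F')\le\rho_r\}$, let $\pi_\infty:=\lim_r\pi_r\geq 2^{-Cn}$, and put $r_0:=\lceil\sqrt n\,\rceil$.

The next lemma uses the pin down technique of Chawla, Forghani, Frisch and Tiozzo \cite{CFFT}, in which the position of the walk is recovered from the boundary point and some extra data of small entropy. Here it recovers the position only approximately.

\begin{lem}\label{L:pin}
If $(\x,F)$ has law $\vol^k\otimes P$, then $\E\log(\pi_{r_0}(F)/\pi_\infty(F))\ge\delta n/2$.
\end{lem}

\begin{proof}
By bounded geometry, $\X$ has a partition into cells of diameter at most $2^{-r_0}$, such that a ball of radius $R$ meets at most $2^{C(R+r_0)}$ cells. Take the $p^i$ orthonormal, and let $\mathcal Q$ be the list of the cells containing the frames $Fp^i$.

For each $i$, record the integers $a=\lfloor\log\|A_n\|\rfloor$ and $R=\lceil\log(3+Z_n)\rceil$. They have entropy $O(\log n)$, and $\E R\le C$. Let $B\in\SL_2(\R)$ be the symmetric matrix which multiplies the line $p^{-1}\xi$ by $2^{-a}$. By Lemma \ref{L:basic}(b), $\|A_npB^{-1}\|\le3+Z_n$. Hence $Fp$ lies within distance $CR$ of the known frame $pB$. It follows that $H(\mathcal Q\mid\x,\xi(\x))\le Ck\sqrt n$. Therefore
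$$\E\log\frac{\pi_{r_0}(F)}{\pi_\infty(F)}\ge H(w_n\mid\x,\mathcal Q)\ge H(w_n\mid\x,\xi(\x))-H(\mathcal Q\mid\x,\xi(\x))\ge\frac{\delta n}2.\qedhere$$
\end{proof}

As $r$ grows, $\pi_r(F)$ may decrease through many small drops or through a few large ones, and we have to keep track of both. Fix a large constant $\Delta\ge4/\kappa$, depending on $k$. For each $F$ we \emph{select} certain values of $r$, starting from $r=r_0$, as follows.
\begin{itemize}
\item If $\pi_r<2^\Delta\pi_{r+1}$, select $r$ with \emph{length} $\ell=0$, and pass to $r+1$.
\item Otherwise, let $\ell\ge1$ be maximal such that $\pi_r\ge2^{\Delta\ell}\pi_{r+\ell}$. Select $r$ with length $\ell$, and pass to $r+\ell$.
\end{itemize}
Note that $\ell\le Cn/\Delta$.

\begin{defin}
We call $(F,F')$ a \emph{close pair} of \emph{depth} $r$ and length $\ell$ if $\rho_{r+1}<d(F,F')\le\rho_r$, and $r$ is selected for $F$ with length $\ell$. Its \emph{weight} is
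$$\Gamma(F,F'):=\frac{P(F)P(F')}{n\,\pi_r(F)}.$$
Its \emph{forward weight} is $\Gamma/P(F)$, and its \emph{backward weight} is $\Gamma/P(F')$.
\end{defin}

\begin{lem}\label{L:weights}
\begin{enumerate}
\item[(a)] For fixed $F$, the close pairs of a given depth have total forward weight at most $1/n$. The sum over all close pairs of $\ell+10$ times the forward weight is comparable to $\frac1n\log(\pi_{r_0}(F)/\pi_\infty(F))$, up to a factor $C_*$. In particular it is at most $C_*$.
\item[(b)] For fixed $F'$, the close pairs of depth $r$ and length $\ell$ have total backward weight at most $C_*2^{-\Delta\ell/2}/n$. The sum over all close pairs of $\ell+10$ times the backward weight is at most $C_*n^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The forward weight at a selected depth is $(1-\pi_{r+1}/\pi_r)/n$. If $\ell=0$, this is comparable to $\frac1n\log(\pi_r/\pi_{r+1})$. If $\ell\ge1$, it is comparable to $1/n$, while $\Delta\ell\le\log(\pi_r/\pi_{r+\ell})\le\Delta(\ell+1)$ by maximality. Now sum over the selected depths.

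(b) Split the $\rho_r$-ball about $F'$ into at most $C^{k(\ell+1)}$ sets $E$ of diameter at most $\rho_{r+\ell}$. If $F\in E$ selects $r$ with length $\ell$, then $\pi_r(F)\ge2^{\Delta\ell}P(E)$. For $\Delta$ large this gives the first bound.

By \eqref{E:padding}, a pair of depth $r$ also has $\pi_r(F)\ge\pi_{r+g}(F')$. So the backward weight at depth $r$ is at most
$$\frac1n\min\Big(C_*,\frac{\pi_r(F')}{\pi_{r+g}(F')}-1\Big)\le\frac{C_*}n\log\frac{\pi_r(F')}{\pi_{r+g}(F')}.$$
The sum over $r$ is at most $C_*g$. Since $g,\ell\le Cn$, the second bound follows.
\end{proof}

\subsection{Switches}
Until the proof of Proposition \ref{P:main}, we fix an index $i$.

A \emph{switch} at time $j\ge n$ is a pair of configurations $(\omega,\omega')$ which differ only in the words $F,F'$ read during $(j-n,j]$, where $(F,F')$ is a close pair at $\x_{j-n}$. We put a measure on switches, still called their weight, by sampling $\omega$ and using forward weights. Sampling $\omega'$ and using backward weights gives the same measure. The \emph{mass} of a set of switches is the integral of $\ell+10$ over it.

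Unless we say otherwise, quantities are computed in $\omega$. Let $q$ be the frame $(\eta^i_j,(\eta_j^{i})^\perp)$, and write $q':=F'F^{-1}q=\exp_qv$. Let $L$ and $L_t$ be the forms of Lemma \ref{L:diff} at $q$, for the maps after time $j$. Put
$$\bar t:=\min(n,\lceil\log^2r\rceil),\qquad \mathsf s:=\sin\big(E^+(A^i_{j-n,j}),E^-(A^i_{j,j+\bar t})\big),\qquad \phi:=2\log\mathsf s-\log|L_{\bar t}(v)|.$$
The number $L_{\bar t}(v)$ does not change if $q$ is rotated. Hence $\phi$ depends only on $\x_{j-n}$, on $F$ and $F'$, and on the next $\bar t$ maps.

\begin{defin}
Given parameters $K$ and $r_1$, a switch is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $|v|=d(F,F')$, $\ell\le\log r$, and $r\le r_1$;
\item[(R2)] $\mathsf s\ge2^{-K}$ and $2^{-K}\le2^r|L_{\bar t}(v)|\le2^K$;
\item[(R3)] starting from time $j$, the index $i$ wins the race to $r$.
\end{enumerate}
We let $j+\tau$ be the time at which this race ends.
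\end{defin}

Note that (R2) implies $|\phi-r|\le3K$.

\begin{lem}\label{L:regular}
We can choose $K=K(k,\delta)$ and $r_1=r_1(n)$ so that the regular switches at a given time have mass at least $c_*$.
\end{lem}

\begin{proof}
By Lemmas \ref{L:pin} and \ref{L:weights}(a), all the switches have mass at least $c_*$. By symmetry among the $k$ points, at least a fraction $1/k$ of this mass has $|v|=d(F,F')$. By Lemma \ref{L:weights}(b), the switches with $\ell>\log r$ have mass $o(1)$.

The point $x^i_j$ has law $\vol$, and each $\omega$ carries mass at most $C_*$. So, losing at most half of the mass, we may assume that the minimum in Lemma \ref{L:nondeg}(a) is at least $c_*$ at $x_j^i$. Condition on $\F_{\le j}$ and on $F'$. By Lemmas \ref{L:basic} and \ref{L:diff}, if $K$ is large then (R2) has conditional probability at least $c_*$.

For each $r$, the mass retained so far at depth $r$ is a bounded $\F_{\le j+\bar t}$-measurable function of $\omega$. On the other hand, (R3) is $\F_{\ge j+\lceil r^{1/40}\rceil}$-measurable. By \eqref{E:cov} and Lemma \ref{L:race}, imposing (R3) keeps a fraction at least $1/2k$ of the mass, up to an error $\sum_{r\ge r_0}C_*\exp(-c_*r^{1/40})=o(1)$. Finally, take $r_1$ large.
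\end{proof}

We now locate the digits affected by a switch. Put
$$\sigma:=-\log|z^i(\omega)-z^i(\omega')|,\qquad I:=\big[\lfloor\sigma\rfloor-5,\ \lfloor\sigma\rfloor+5+\ell\big).$$

\begin{defin}
A regular switch is \emph{good} if:
\begin{enumerate}
\item[(G1)] in both configurations, $|\sigma-b^i_j-\phi|\le2^{-\ell}$;
\item[(G2)] in both configurations, $b^i_t\le\sigma-\frac12r^{1/20}$ for $0\le t\le j+\tau$;
\item[(G3)] the digits $(i,T)$ with $T\in I$ are read before time $j+2r_1^2$, at the same lattice steps of the two schedules, and at these steps the boxes of $\omega$ and $\omega'$ have the same sides of index $i'\ne i$;
\item[(G4)] $z^i(\omega)$ and $z^i(\omega')$ lie in the same interval of generation $\min I$.
\end{enumerate}
\end{defin}

\begin{lem}\label{L:good}
The regular switches at time $j$ which fail one of \textup{(G1)--(G3)} have mass $o(1)$, uniformly in $j$. Given all the data except $U$, \textup{(G4)} fails with probability at most $1/32$.
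\end{lem}

\begin{proof}
The second claim is immediate from the definition of $\sigma$. For the first, we may assume that in both configurations, and for each of the $k$ points,
\begin{equation}\label{E:past}
\max_{0\le t\le j}b_t\le b_j+n^{1/100},\qquad \sin\big(\eta_j,E^+(A_{j-n,j})\big)\le e^{-cn}.
\end{equation}
Indeed, this fails with probability at most $C_*\exp(-cn^{1/100})$, and each configuration carries mass at most $C_*n^2$. Note that $n^{1/100}\le r^{1/50}$.

Next, condition on $\F_{\le j}$ and on $F'$. Define $q,q',L$ for each of the $k$ points as we did for the $i$th. With conditional probability $1-o(1)$, uniformly in $r\ge r_0$, the following hold for each point:
\begin{itemize}
\item the conclusions of Lemma \ref{L:diff}, with $\rho=\rho_r$;
\item $\|L\|\le r$ and $\sin(\eta_j,\xi_j)\ge1/r$;
\item $\|L-L_{\bar t}\|\le e^{-c\bar t}$ and $\sin(\xi_j,E^-(A_{j,j+\bar t}))\le e^{-c\bar t}$;
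\item $b_t-b_s\ge\max\big(c(t-s),\,2\log\|A_{s,t}\|\big)-r^{1/40}$ whenever $j\le s\le t\le j+2r^2$.
\end{itemize}
The total mass is at most $C_*$, so we may assume these too.

The images at time $j$ of the frame $(\eta_0,\eta_0^\perp)$ in the two configurations are $qB$ and $q'B$, with the same triangular matrix $B$. Hence, for each point,
\begin{equation}\label{E:difference}
z(\omega')-z(\omega)=2^{-b_j}\big(\cot\Xi(q')-\cot\Xi(q)\big),\qquad |\sin\Xi(q)|=\sin(\eta_j,\xi_j).
\end{equation}
For the $i$th point, Lemma \ref{L:diff}(a) and (R2) give $|\sigma-b^i_j-\phi|\le C_*e^{-c\bar t}$. This is at most $2^{-\ell-1}$, because $\ell\le\min(\log r,Cn/\Delta)$ and $\Delta$ is large.

Let $\tau':=\tau+\lceil r^{1/15}\rceil$. By (R3), for $t\le\tau'$ all the norms $\|A_{j,j+t}\|$ are at most $2^{r/2+Cr^{1/15}}\le\rho_r^{-2/3}$. So Lemma \ref{L:diff}(b) gives, for each point,
\begin{equation}\label{E:sameb}
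|b_t(\omega')-b_t(\omega)|\le2^{-r/5}\qquad\text{for }j\le t\le j+\tau'.
\end{equation}
This completes the proof of (G1).

By Definition \ref{D:race}, $b^i_t\le b^i_j+r-r^{1/20}+Cr^{1/40}$ for $j\le t\le j+\tau$. Together with \eqref{E:past} and \eqref{E:sameb}, this gives (G2).

By the last item of the list, $b^i_{j+\tau'}\ge b^i_j+r+cr^{1/15}$. Hence the digits of $I$ are read between the times $j+\tau$ and $j+\tau'$. Since $\tau\ge cr$, during this period all the running maxima of the $b_t$ are attained after time $j$, in both configurations. By \eqref{E:sameb}, the two schedules coincide during this period, except for a set of $U'$ of measure at most $Ckr^22^{-r/5}$.

Finally, let $i'\ne i$. By (R3), $T^{i'}_{j+\tau'}\le b_j^{i'}+r-\frac12r^{1/10}$. By \eqref{E:difference}, the two values of $z^{i'}$ differ by at most $Cr^32^{-b^{i'}_j-r}$. So the sides of index $i'$ agree, except for a set of $U$ of measure $o(1)$. This proves (G3).
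\end{proof}

\subsection{Switches produce information}

\begin{lem}\label{L:info}
\begin{enumerate}
\item[(a)] For every good switch, the first ten digits of $I$ have total information at least $1$ in one of the two configurations.
\item[(b)] Let $\ell\ge1$ and $N\ge r_1^2$. The good switches of length $\ell$ at times $j\le N$ for which $\Sigma^i(I)<\ell/2$ in $\omega$ have total weight at most $C_*2^{-\ell/4}N$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a configuration $\omega'$ and integers $T$ and $l$. Let $J$ be an interval of generation $T+l$, contained in the interval of generation $T$ around $z^i(\omega')$. Form the product of the $l$ ratios which defines $2^{-\Sigma^i([T,T+l))}$ in $\omega'$, but with the $i$th sides of the boxes replaced by the ancestors of $J$, and with $0/0=0$. Call the result $Q(J)$. Summing over the digits of $J$ from last to first shows that $\sum_JQ(J)\le1$.

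Let $(\omega,\omega')$ be good, with $\min I=T$ and $l\le\ell+10$. By (G3) and (G4), in either configuration $\Sigma^i([T,T+l))=-\log Q(J)$, where $J$ contains the value of $z^i$ in that configuration. For $l=10$ the two intervals $J$ are distinct, so one of them has $Q(J)\le1/2$. This proves (a).

For (b), fix $\omega'$. Sort the good switches $(\omega,\omega')$ of length $\ell$ into classes, according to $T=\min I$ and to the interval $J\ni z^i(\omega)$ of generation $T+\ell+10$. Let $w(T,J)$ be the backward weight of a class. There are at most $C_*N$ values of $T$, and for each of them at most $2^{\ell/2}$ intervals have $Q(J)>2^{-\ell/2}$. By the Cauchy--Schwarz inequality, it suffices to show that
\begin{equation}\label{E:collision}
\E\sum_{T,J}w(T,J)^2\le C_*2^{-\ell}N.
\end{equation}

Two switches in the same class have $|\sigma_1-\sigma_2|\le2^{-\ell}$. By (G1), in $\omega'$ we then have
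$$|b^i_{j_1}+\phi_1-b^i_{j_2}-\phi_2|\le3\cdot2^{-\ell}.$$
Let $s_0:=10n\lceil2^{\Delta\ell/4}\rceil$. Given the first switch and $j_2$, this inequality leaves $O(K)$ choices for the depth of the second. By Lemma \ref{L:weights}(b), the pairs with $|j_1-j_2|<s_0$ contribute at most $C_*Ns_02^{-\Delta\ell/2}/n\le C_*2^{-\ell}N$.

For the remaining pairs we keep only the conditions (R1) and (R2). At each time $j$, consider the sum of the Dirac masses at the points $\phi$, multiplied by the backward weights. This random measure is a fixed function of $\x_{j-n}$ and of the maps of $\omega'$ in $(j-n,j+n]$. Its mass has mean at most $C_*$, and is always at most $C_*n^2$. Proposition \ref{P:renewal}, with $\epsilon=3\cdot2^{-\ell}\ge s_0^{-\kappa}$, bounds the contribution of these pairs by
$$C_*N\big(2^{-\ell}+n^4\exp(-s_0^\kappa)\big)\le C_*2^{-\ell}N.$$
This proves \eqref{E:collision}.
\end{proof}

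Let $\ell_1$ be a large integer, to be fixed in a moment. Put $\hat\ell:=\ell$ if $\ell\ge\ell_1$, and $\hat\ell:=0$ otherwise. The \emph{window} of a switch is the initial segment $\hat I\subset I$ of length $\hat\ell+10$. Let $M_n$ be the integral of $\hat\ell+10$ over the regular switches at a given time.

By Lemma \ref{L:regular}, $M_n\ge c_*/\ell_1$. On the other hand, $\sum_{\ell\ge\ell_1}C_*(\ell+10)2^{-\ell/4}$ is exponentially small in $\ell_1$, where $C_*$ is the constant of Lemma \ref{L:info}(b). We fix $\ell_1=\ell_1(k,\delta)$ so that this sum is at most $M_n/10$ for all large $n$. Then $c_*\le M_n\le C_*$.

\subsection{Covering the digits}
A \emph{mark} of a configuration is a regular switch of which it is either the first or the second member. The weight $w$ of the mark is the forward weight in the first case, and the backward weight in the second. The mark is \emph{successful} if the switch is good and, in the given configuration,
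\begin{equation}\label{E:success}
\Sigma^i(\hat I)\ge|\hat I|/22.
\end{equation}
For a large $N$, we define a random function on $\R$ by
$$\Theta_n:=\sum w\,\mathbf 1_{\hat I},$$
where the sum runs over the successful marks at times $n\le j\le N$.

\begin{lem}\label{L:moments}
For $n$ large, and $N$ large in terms of $n$:
\begin{enumerate}
\item[(a)] $\E\int\Theta_n\ge M_nN/2$;
\item[(b)] $\E\int\Theta_n^2\le C_*N$;
\item[(c)] $\E\int\Theta_n\Theta_{n'}\le CM_nM_{n'}N$, provided $n$ is large in terms of $n'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{L:good}, at each time the good switches account for at least $\frac{31}{32}M_n-o(1)$. By Lemma \ref{L:info}(a), each good switch with $\ell<\ell_1$ is successful for one of its members. By Lemma \ref{L:info}(b) and the choice of $\ell_1$, the other good switches are successful for their first member, apart from a total of $M_nN/10$.

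(b) By (G1), the window of a good switch lies in $b^i_j+\tilde I$, where $\tilde I:=[\phi-7,\phi+\hat\ell+6]$. For a fixed time and a fixed $u\in\R$, the marks with $u\in\tilde I$ have total weight at most $C_*/n$. For forward weights, this holds because the intervals $[r,r+\max(\ell,1))$ selected for $F$ are disjoint. For backward weights, it follows by summing the first bound of Lemma \ref{L:weights}(b). Hence the pairs of marks whose times differ by less than $10n$ contribute at most $C_*N$.

For the other pairs, note that two intervals $I_1,I_2$ of length at least $1$ satisfy
\begin{equation}\label{E:overlap}
|I_1\cap I_2|\le\mathrm{Leb}\{(u,v)\in I_1\times I_2:|u-v|\le1\}.
\end{equation}
Keep only the conditions (R1) and (R2), and apply Proposition \ref{P:renewal} with $\epsilon=1$ to the measures $\sum w\,\mathrm{Leb}|_{\tilde I}$. This again gives $C_*N$.

(c) Here we must keep (R3), so as not to lose a factor depending on $k$. Consider a good switch with block length $n$ at time $j$, of depth $r$, whose race ends at time $j+\tau$. Suppose that its window meets the window of a good switch with block length $n'$ at time $j'$. The depth of the latter is at most $r_1(n')$, so $b^i_{j'}\ge\sigma-O_{n'}(1)$. By (G2), and since $b^i$ has bounded increments,
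$$j'\ge j+\tau+s_0,\qquad\text{where } s_0:=\lfloor cr^{1/20}\rfloor .$$
For $n$ large we have $s_0\geq 10n'$.

Fix $j,r,\tau$, and move the origin of time to $j+\tau$. Let $\alpha$ be the sum of the measures $w\,\mathrm{Leb}|_{b^i_j-b^i_{j+\tau}+\tilde I}$ over all marks with block length $n$ and with these values of $j,r,\tau$. It is $\F_{\le j+\tau}$-measurable, because $\tau\ge\bar t$ and the race is over by then. Let $\beta_s$ be the sum of the measures $w\,\mathrm{Leb}|_{\tilde I}$ over all marks with block length $n'$ at time $j+\tau+s$. We apply \eqref{E:overlap} and Proposition \ref{P:renewal}, with $n'$ in place of $n$ and with $\epsilon=1$.

We have $\E\beta(\R)\le4M_{n'}$, and the sum of $\E\alpha(\R)$ over $r$ and $\tau$ is at most $4M_n$. So each $j$ contributes at most
$$CM_nM_{n'}+\sum_{r\ge\sqrt n}C_*r^2n^4\exp(-cr^{\kappa/20})=CM_nM_{n'}+o(1).$$
Since $M_nM_{n'}\ge c_*$, the claim follows.
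\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Choose block lengths $n_1<\dots<n_p$, each large in terms of the previous ones. Put $\Theta:=\sum_a\Theta_{n_a}$ and $M:=\sum_aM_{n_a}\ge c_*p$. If $p$ is large in terms of $k$ and $\delta$, then for all large $N$ Lemma \ref{L:moments} gives
$$\E\int\Theta\ge MN/2,\qquad \E\int\Theta^2\le(C_*p+CM^2)N\le2CM^2N.$$
By the Cauchy--Schwarz inequality,
$$\E\,|\{\Theta>0\}|\ge cN,$$
where $c$ depends on neither $k$ nor $\delta$.

The set $\{\Theta>0\}$ is a finite union of windows which satisfy \eqref{E:success}. Their digits are read before time $N':=N+2\max_ar_1(n_a)^2$. Any finite family of intervals has a subfamily with the same union which covers no point more than twice. Hence
$$\E\,\Sigma^i([0,T^i_{N'}))\ge cN/44.$$
This holds for every $i$, and we may take the same $N'$ for all of them. Summing over $i$ and using Lemma \ref{L:budget}, we get $ckN/44\le N'H(\mu)+Ck$. Letting $N\to\infty$ gives $k\le44H(\mu)/c$.
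\end{proof}

\begin{proof}[Proof of Theorems \ref{T:points} and \ref{T:main}]
Let $k\ge2$ exceed the constant in Proposition \ref{P:main}. Then $H(w_n\mid\x,\xi(\x))=o(n)$, and Theorem \ref{T:points} follows from Lemma \ref{L:criterion}.

In particular the stable line field generates $\mathcal I$, since together with the independent variable $\x$ it determines $\xi(\x)$ almost surely. A non-trivial analytic diffeomorphism of a connected surface fixes a set of area zero. So the action in Theorem \ref{T:main} is essentially free, and that theorem follows as well.
\end{proof}

\end{document}
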